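\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ncrank}{nc-rank}
\DeclareMathOperator{\spn}{span}
\newcommand{\F}{\mathbf{F}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Matrices of sublinear size detect nonzero branching programs\\ and separate rank from noncommutative rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how large $d$ must be for a nonzero noncommutative algebraic branching program with $n$ nodes to take a nonzero value on $d\times d$ matrices. Bogdanov and Wee (2005) conjectured that $d=O(\log n)$ suffices. The general bounds known to us are linear in $n$.

Our main result is that $d=O(n^{2/3})$ suffices. Equivalently, a branching program for a polynomial identity of $d\times d$ matrices has $\Omega(d^{3/2})$ nodes. As a consequence, if a symbolic matrix of rank $r$ has larger noncommutative rank, then a blow-up of size $O(r^{2/3})$ already shows this. We do not prove the conjecture. For identities that come from linear dependence we prove the stronger lower bound $2^{\Omega(\sqrt d)}$, and we show that the analogue of the conjecture for circuits of polynomial degree is false.
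\end{abstract}

\section{Introduction}\label{sec:intro}
A noncommutative polynomial can be tested for being zero by evaluating it on matrices. The test fails exactly when the polynomial is a {\em polynomial identity} of the algebra $M_d$ of $d\times d$ matrices. Every nonzero identity of $M_d$ has degree at least $2d$, and the standard polynomial attains this bound~\cite{AL}.

Suppose that the polynomial is given by an {\em algebraic branching program} (ABP). This is an acyclic digraph with a source, a sink, and affine linear forms on the arcs. It computes the sum, over all source--sink paths, of the ordered products of the labels. An ABP with $n$ nodes has degree less than $n$, so matrices of size about $n/2$ suffice. Bogdanov and Wee~\cite{BW} conjectured that identities of $M_d$ need ABPs of size $2^{\Omega(d)}$. As far as we know, no superlinear lower bound has been proved. We give one. Throughout, $\F$ is an infinite field of any characteristic.

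\begin{thm}\label{thm:main}
Let $f\neq0$ be computed by an ABP over $\F$ with $n$ nodes. If $h\ge2$ and $n\le\binom h3$, then $f$ is not an identity of $M_d$ for any $d\ge\binom h2$. In particular, matrices of size $O(n^{2/3})$ suffice.
\end{thm}

The same question arises in the noncommutative Edmonds' problem. Consider a symbolic matrix
\begin{align}\label{eq:A}
A=A_1x_1+A_2x_2+\cdots+A_mx_m
\end{align}
with coefficient matrices over $\F$. Its {\em blow-up} of size $d$ is obtained by substituting $d\times d$ matrices for the variables. Let $\rank_dA$ be the largest rank obtained in this way. The {\em noncommutative rank} is $\ncrank A=\max_d\rank_d(A)/d$, and $\rank A=\rank_1A$. If $\rank A=r<\ncrank A$, then a blow-up of size $r+1$ has rank greater than $(r+1)r$. This is the starting step of the algorithm of Ivanyos, Qiao, and Subrahmanyam~\cite{IQS17,IQS18}. We reduce the size needed for this step.

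\begin{thm}\label{thm:blowup}
Let $A$ be of the form~\eqref{eq:A} with $\rank A=r<\ncrank A$. If $r+2\le\binom h3$, then $\rank_dA>dr$ for every $d\ge\binom h2$.
\end{thm}

Our argument has a parallel in the algorithm of Hirai and Iwamasa~\cite{HI} for generic partitioned matrices with $2\times2$ blocks. They follow a Wong sequence block by block, as a walk labeled by subspaces. A block is entered again only when its label strictly changes. Hence the number of visits is bounded by the dimension of the block, and not by the length of the walk.

We prove a similar bound for the layers of an ABP, which we obtain from a Wong sequence. Each layer has a {\em level}: the largest matrix size on which everything computed at that layer vanishes. We show that whenever the level rises, a subspace attached to each nearby earlier layer strictly grows. So a layer of width $k$ allows at most $k$ rises nearby. A fast rise of the level therefore needs wide layers, and a slow rise needs many layers.

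Theorem~\ref{thm:main} falls far short of the conjecture. Two further results indicate where the truth may lie. They concern identities that hold because their arguments are linearly dependent, such as the Capelli identities and the identities of algebraicity. For these, ABPs have size $2^{\Omega(\sqrt d)}$ (Theorem~\ref{thm:thin}). On the other hand, one such identity has a circuit whose size and degree are both $2^{O(\sqrt{d\log d})}$ (Theorem~\ref{thm:circuit}).

\paragraph{Related work.}
Arvind, Joglekar, Mukhopadhyay, and Raja~\cite{AJMR} proved that a nonzero polynomial with $t$ monomials is not an identity in size $O(\log t)$. An ABP can have exponentially many monomials, so this gives no sublinear bound for ABPs. The hitting sets of Forbes and Shpilka~\cite{FS} use matrices whose size is linear in the degree.

Derksen and Makam~\cite{DM} showed that blow-ups of size $n-1$ attain the nc-rank of an $n\times n$ symbolic matrix, and that size of order $\sqrt n$ can be necessary. Their upper bound is the one external theorem used in the proof of Theorem~\ref{thm:main}. Iwamasa~\cite{I} studies the blow-up size for coefficient matrices of low rank. Wong sequences were brought into Edmonds' problem by Ivanyos, Karpinski, Qiao, and Santha~\cite{IKQS}. Our layered form is close to Nisan's description of minimal homogeneous ABPs~\cite{N91}.

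\paragraph{Organization.}
Section~\ref{sec:layered} defines layered forms and reduces both theorems to one statement about them. Section~\ref{sec:level} proves that statement. Section~\ref{sec:thin} treats identities that come from linear dependence. Section~\ref{sec:remarks} discusses the limits of the method.

\section{Layered form}\label{sec:layered}

\subsection{Notations}
Polynomials and power series are over $\F$ in noncommuting variables $x_1,\dots,x_m$. For a matrix $Q$ of polynomials and a tuple $W\in M_d^m$, let $Q(W)$ be the block matrix obtained by evaluating each entry. Let $\rank_dQ$ be the maximum of $\rank Q(W)$ over $W\in M_d^m$. It is attained on a nonempty Zariski open set. Since $\F$ is infinite, finitely many such sets have a common point.

We say that $Q$ {\em vanishes on $M_d$} if $\rank_dQ=0$. By convention, everything vanishes on $M_0$. Taking direct sums shows that vanishing on $M_d$ implies vanishing on $M_{d-1}$. If a polynomial vanishes on $M_d$, then so does each of its homogeneous components.

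A {\em linear matrix} is a matrix $A$ with entries of degree at most one. We define $\ncrank A=\max_d\rank_d(A)/d$ as before.

\begin{thm}[Derksen and Makam~\cite{DM}; see also~\cite{IQS18}]\label{thm:DM}
If a linear matrix $A$ has at most $p$ rows, then $\rank_dA=d\cdot\ncrank A$ for every $d\ge p$.
\end{thm}

The theorem is usually stated for square matrices of full nc-rank without constant term. The form above follows in two steps. First, pass to a square submatrix whose size and nc-rank both equal $\ncrank A$. Second, multiply the constant term by a new variable; its generic value is invertible and can be divided out.

A {\em realization of size $n$} of a power series $s$ consists of vectors $u,v\in\F^n$ and $n\times n$ matrices $B_1,\dots,B_m$ such that the coefficient of each word $w=x_{a_1}\cdots x_{a_j}$ in $s$ is $u^\top B_wv$. Here $B_w:=B_{a_1}\cdots B_{a_j}$.

An ABP with $n$ nodes gives a realization of size $n$. Indeed, its labeled adjacency matrix is $C_0+\sum_aC_ax_a$ with $C_0$ nilpotent. Take $B_a=(I-C_0)^{-1}C_a$, let $u$ be the unit vector of the source, and let $v$ be $(I-C_0)^{-1}$ times the unit vector of the sink.

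The {\em lowest part} of a nonzero series is its nonzero homogeneous component of least degree.

\subsection{Definition and statements}
A {\em layered form} is a sequence $L_1,\dots,L_T$ in which $L_i=\sum_aL_{i,a}x_a$ is a $k_{i-1}\times k_i$ matrix of linear forms, $k_0=k_T=1$, and the following holds:
\begin{description}
\item[(Span)] For each $i$, the columns of $L_{i,1},\dots,L_{i,m}$ together span $\F^{k_{i-1}}$.
\end{description}
It {\em computes} the polynomial $L_1L_2\cdots L_T$. We call $k_i$ the {\em width} of layer $i$, and $k_0+\cdots+k_T$ the {\em size} of the form.

\begin{prop}\label{prop:layered}
Let $s\ne0$ have zero constant term and a realization of size $n$. Then the lowest part of $s$ is computed by a layered form of size at most $n$.
\end{prop}

The following is proved in Section~\ref{sec:level}.

\begin{thm}\label{thm:layered}
Let $h\ge2$. If a layered form computes an identity of $M_d$ with $d\ge\binom h2$, then its size is greater than $\binom h3$.
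\end{thm}

\subsection{Proofs}

\subsubsection{Proof of Proposition~\ref{prop:layered}}
Let $T\ge1$ be the degree of the lowest part. Consider the Wong sequence
\[
Y_{-1}:=\{0\},\qquad Y_j:=\spn\{B_wv \mid w \text{ has length at most } j\}\quad(j\ge0),
\]
and put $Z_j:=Y_j/Y_{j-1}$. Each $B_a$ induces a map $Z_j\to Z_{j+1}$, and the images of these $m$ maps span $Z_{j+1}$. The space $Z_0$ is spanned by $v\neq0$.

By the choice of $T$, the functional $u^\top$ vanishes on $Y_{T-1}$ but not on $Y_T$. It therefore induces a surjection $Z_T\to\F$.

Let layer $0$ be $\F$, and let layer $i$ be $Z_{T-i}$ for $1\le i\le T$, with $v$ as the basis of $Z_0$. Let $L_{i,a}$ be the map induced by $B_a$ from layer $i$ to layer $i-1$; for $i=1$, compose it with the surjection onto $\F$. Then (Span) holds. The coefficient of a word $w$ of length $T$ in $L_1\cdots L_T$ is $u^\top B_wv$. The size is at most $\sum_{j=0}^T\dim Z_j\le n$. \qed

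\subsubsection{Proof of Theorem~\ref{thm:main}}
Suppose that $f$ is an identity of $M_d$ with $d\ge\binom h2$. Then its constant term is zero, and its lowest part is an identity of $M_d$. Proposition~\ref{prop:layered} and Theorem~\ref{thm:layered} give $n>\binom h3$. \qed

\subsubsection{Proof of Theorem~\ref{thm:blowup}}
Choose $\xi\in\F^m$ with $\rank A(\xi)=r$. After constant row and column operations,
\[
A(\xi+x)=\begin{pmatrix}I_r-B(x)&C(x)\\ D(x)&E(x)\end{pmatrix},
\]
where $B,C,D,E$ are matrices of linear forms. Let $S:=E-\sum_{j\ge0}DB^jC$ be the Schur complement, a matrix of power series with zero constant term. For $W\in M_d^m$ and an indeterminate $\varepsilon$, we have
\begin{align}\label{eq:schur}
\rank A(\xi I+\varepsilon W)=dr+\rank S(\varepsilon W)
\end{align}
over the field $\F((\varepsilon))$.

The maximum of the left side over $W$ is $\rank_dA$. It is at least $\rank_dA$ because we may specialize $\varepsilon$ to $1$. It is at most $\rank_dA$ because a minor vanishing at all points over the infinite field $\F$ is the zero polynomial.

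Since $\ncrank A>r$, equation~\eqref{eq:schur} shows that some entry $s$ of $S$ is nonzero. This entry has a realization of size $r+2$, with one initial state, the $r$ states of $B$, and one final state. By Proposition~\ref{prop:layered} and Theorem~\ref{thm:layered}, the lowest part of $s$ is nonzero at some $W\in M_d^m$. Its value is the lowest coefficient of $s(\varepsilon W)$. Hence $S(\varepsilon W)\ne0$, and \eqref{eq:schur} gives $\rank_dA>dr$. \qed

\section{Level}\label{sec:level}
In this section we fix a layered form $L_1,\dots,L_T$. For $0\le a\le i\le T$, put
\[
Q_{a,i}:=L_{a+1}L_{a+2}\cdots L_i,
\]
where $Q_{a,a}$ is the identity matrix of size $k_a$. The row vector $Q_{0,i}$ lists the polynomials computed at layer $i$.

\subsection{Definition}
The {\em level} $\lambda_i$ is the supremum of the integers $d\ge0$ such that $Q_{0,i}$ vanishes on $M_d$. Since $Q_{0,0}=1$, we have $\lambda_0=0$.

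\begin{lem}\label{lem:step}
$\lambda_{i-1}\le\lambda_i\le\lambda_{i-1}+1$ for $1\le i\le T$.
\end{lem}
\begin{proof}
The first inequality follows from $Q_{0,i}=Q_{0,i-1}L_i$.

For the second, suppose that $Q_{0,i}$ vanishes on $M_{d+1}$ with $d\ge1$. Take any $W\in M_d^m$ and any $y_1,\dots,y_m\in\F^d$, and substitute
\[
x_a\mapsto\begin{pmatrix}W_a&y_a\\0&0\end{pmatrix}.
\]
The upper right block of a word $x_{a_1}\cdots x_{a_i}$ becomes $W_{a_1}\cdots W_{a_{i-1}}y_{a_i}$. Hence, for every $z\in\F^{k_i}$,
\[
\sum_{a}(Q_{0,i-1}L_{i,a}z)(W)\,y_a=0 .
\]
The vectors $y_a$ are arbitrary, so each polynomial $Q_{0,i-1}L_{i,a}z$ vanishes on $M_d$. By (Span), the vectors $L_{i,a}z$ span $\F^{k_{i-1}}$. Thus $Q_{0,i-1}$ vanishes on $M_d$.
\end{proof}

For $1\le g\le\lambda_T$, let $i(g)$ be the least index whose level is $g$. By Lemma~\ref{lem:step}, it exists and $1\le i(1)<i(2)<\cdots$. The vector $Q_{0,i(g)}$ vanishes on $M_g$, whereas $Q_{0,i(g)-1}$ does not.

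\subsection{Rises within a window}
A rise of the level to $g$ is an event on matrices of size $g$. To count rises, we have to compare events on matrices of different sizes. The next lemma permits this within a window of small total width. Put
\[
\sigma(a,i):=k_a+k_{a+1}+\cdots+k_{i-1}.
\]

\begin{lem}\label{lem:free}
For $a\le i$ there is an integer $\rho(a,i)\ge0$ such that
\[
\rank_dQ_{a,i}=d\,\rho(a,i)\qquad\text{for all } d\ge\max\{1,\sigma(a,i)\}.
\]
Moreover, $k_a=\rho(a,a)\ge\rho(a,a+1)\ge\cdots\ge\rho(a,T)$.
\end{lem}
\begin{proof}
The case $i=a$ is clear. For $i>a$, consider the linear matrix
\[
A=\begin{pmatrix}
L_{a+1}&&&\\
-I&L_{a+2}&&\\
&\ddots&\ddots&\\
&&-I&L_i
\end{pmatrix},
\]
which has $\sigma(a,i)$ rows. A vector $(v_{a+1},\dots,v_i)$ lies in the right kernel of $A(W)$ if and only if $v_j=Q_{j,i}(W)v_i$ for all $j$ and $Q_{a,i}(W)v_i=0$. So $A(W)$ and $Q_{a,i}(W)$ have right kernels of equal dimension. This gives
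\[
\rank A(W)=d(k_{a+1}+\cdots+k_{i-1})+\rank Q_{a,i}(W).
\]
By Theorem~\ref{thm:DM}, we may take $\rho(a,i):=\ncrank A-(k_{a+1}+\cdots+k_{i-1})$. It is an integer because the nc-rank is one. The monotonicity follows from $Q_{a,i}=Q_{a,i-1}L_i$ by taking $d$ large.
\end{proof}

We now come to the counterpart of the bound on visits in~\cite{HI}. The label of layer $a$ is the left kernel of $Q_{a,i}$, and it strictly grows at each rise.

\begin{lem}\label{lem:window}
Let $1\le e<e'\le\lambda_T$. If $\sigma(i(e),i(e'))\le e$, then $k_{i(e)}\ge e'-e$.
\end{lem}
\begin{proof}
Put $a:=i(e)$. Take $g$ with $e<g\le e'$, and put $i:=i(g)$, so that $i>a$. Choose $W\in M_g^m$ at which both $Q_{a,i-1}$ and $Q_{a,i}$ have maximum rank and $Q_{0,i-1}(W)\ne0$. Then
\[
Q_{0,a}(W)\,Q_{a,i-1}(W)\ne0,\qquad Q_{0,a}(W)\,Q_{a,i}(W)=0 .
\]
Thus some row of $Q_{0,a}(W)$ lies in the left kernel of $Q_{a,i}(W)$ but not in that of $Q_{a,i-1}(W)$. The latter kernel is contained in the former, and the two matrices have the same number of rows. Therefore
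\[
\rank_gQ_{a,i}<\rank_gQ_{a,i-1}.
\]
Since $\sigma(a,i-1)\le\sigma(a,i)\le e<g$, Lemma~\ref{lem:free} applies to both sides and yields $\rho(a,i)<\rho(a,i-1)$.

So the nonincreasing sequence $\rho(a,\cdot)$ of nonnegative integers starts at $k_a$ and drops at the $e'-e$ distinct indices $i(e+1),\dots,i(e')$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:layered}}
Put $e_j:=\binom j2$ for $2\le j\le h$. By assumption, $e_h\le\lambda_T$. We claim that
\begin{align}\label{eq:claim}
\sigma(i(e_j),i(e_{j+1}))>e_j\qquad(2\le j<h).
\end{align}
Suppose that this fails for some $j$. For every $e$ with $e_j\le e<e_{j+1}$, we then have $\sigma(i(e),i(e_{j+1}))\le e_j\le e$. Lemma~\ref{lem:window} gives $k_{i(e)}\ge e_{j+1}-e$.

There are $e_{j+1}-e_j=j$ such values of $e$. The layers $i(e)$ are distinct, and each contributes to $\sigma(i(e_j),i(e_{j+1}))$. Hence
\[
\sigma(i(e_j),i(e_{j+1}))\ge j+(j-1)+\cdots+1=e_{j+1}>e_j,
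\]
a contradiction. This proves~\eqref{eq:claim}.

The windows in~\eqref{eq:claim} are disjoint, and none contains layer $0$. The size of the layered form is therefore at least
\[
1+\sum_{j=2}^{h-1}\binom j2=1+\binom h3. \qquad\qed
\]

\section{Identities from linear dependence}\label{sec:thin}
Let $f$ be homogeneous of degree $T\ge1$ in variables $z_1,\dots,z_N$, and put $V:=\F^N$. The coefficients of $f$ define a $T$-linear form on $V$. We call $f$ {\em $d$-thin} if this form vanishes on $U^T$ for every subspace $U\subseteq V$ of dimension at most $d$. Equivalently, $f$ vanishes whenever the $z_i$ are replaced by elements of an algebra that span a space of dimension at most $d$.

A $d^2$-thin polynomial is an identity of $M_d$; the Capelli polynomials are examples. If $f$ is $d$-thin, then
\begin{align}\label{eq:alg}
f(y,xy,x^2y,\dots,x^{N-1}y)
\end{align}
is an identity of $M_d$ by the Cayley--Hamilton theorem. The words $x^iy$ generate a free subalgebra, so \eqref{eq:alg} is nonzero when $f$ is.

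\subsection{A lower bound for branching programs}

\begin{thm}\label{thm:thin}
Let $f\ne0$ be $d$-thin. If $f$ or the polynomial~\eqref{eq:alg} is computed by an ABP with $n$ nodes, then $d\le2\lceil\log_2n\rceil^2$.
\end{thm}

The proof doubles blocks as in~\cite{N92,FS}. Each doubling uses a set-pair argument in the style of Bollob\'as and Lov\'asz~\cite{L}.

\begin{proof}
A realization $(u,B_x,B_y,v)$ of~\eqref{eq:alg} gives one of $f$ of the same size, with matrices $B_x^iB_y$. So in both cases Proposition~\ref{prop:layered} gives a layered form $L_1,\dots,L_T$ for $f$, with $T\le n$ and all widths at most $n$.

For an interval $J$ of indices and a subspace $U\subseteq V$, let $S_J(U)$ be the span of the ordered products $\prod_{i\in J}L_i(v_i)$ with all $v_i\in U$. Its dimension is at most $n^2$. Put $\tau:=\lfloor2\log_2n\rfloor$. We show the following by induction on $\ell$:
\begin{quote}
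If $|J|\le2^\ell$ and a linear functional $\psi$ is nonzero on $S_J(V)$, then $\psi$ is nonzero on $S_J(U)$ for some $U$ of dimension at most $1+\ell\tau$.
\end{quote}
For $|J|=1$ this is clear. Otherwise split $J$ into consecutive intervals $J_1,J_2$ of size at most $2^{\ell-1}$, and put $e:=1+(\ell-1)\tau$. Call a pair $(U,U')$ {\em good} if $\psi(PP')\ne0$ for some $P\in S_{J_1}(U)$ and $P'\in S_{J_2}(U')$. Applying the induction hypothesis to $J_1$ and then to $J_2$, we obtain a good pair of subspaces of dimension at most $e$.

Let $t\le e$ be least such that some good pair has the form
\[
U=\spn(c_1,\dots,c_{e-t},a_1,\dots,a_t),\qquad U'=\spn(c_1,\dots,c_{e-t},b_1,\dots,b_t).
\]
For $R\subseteq\{1,\dots,t\}$, let $U_R$ be spanned by all the $c_j$, the $a_i$ with $i\in R$, and the $b_i$ with $i\notin R$. Write $\bar R$ for the complement of $R$. Goodness of $(U_R,U_{\bar R})$ is a Zariski open condition on $(c,a,b)$. It can be satisfied for each $R$, by exchanging $a_i$ with $b_i$ for $i\notin R$. Hence we may choose $(c,a,b)$ so that all $2^t$ of these pairs are good.

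Pick $P_R\in S_{J_1}(U_R)$ and $P'_R\in S_{J_2}(U_{\bar R})$ with $\psi(P_RP'_R)\ne0$. If $R_1\ne R_2$, then the generating lists of $U_{R_1}$ and $U_{\bar R_2}$ share at least $e-t+1$ entries. By the minimality of $t$, we get $\psi(P_{R_1}P'_{R_2})=0$. So the $2^t$ matrices $P_R$ are linearly independent, and $t\le\tau$. The space $U+U'$ has dimension at most $e+\tau$, and $\psi$ is nonzero on $S_J(U+U')$. This completes the induction.

For $J=\{1,\dots,T\}$, we find that the form of $f$ is nonzero on a subspace of dimension at most $1+\tau\lceil\log_2T\rceil$. Thus $d\le\tau\lceil\log_2T\rceil\le2\lceil\log_2n\rceil^2$.
\end{proof}

\subsection{An upper bound for circuits}
A circuit may reuse intermediate results. Repeated commutators are a classical way to eliminate the Cayley--Hamilton coefficients one at a time. They give small circuits, but of degree exponential in $d$. We eliminate the coefficients in blocks, using anticommuting variables as in Rosset's proof of the Amitsur--Levitzki theorem~\cite{R}.

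\begin{thm}\label{thm:circuit}
For every $d\ge2$ there is a nonzero identity of $M_d$ in two variables whose degree and noncommutative circuit size are both $2^{O(\sqrt{d\log d})}$.
\end{thm}

Consequently, testing circuits of size and degree at most $s$ can require matrices of size $\Omega(\log^2s/\log\log s)$. In particular, size $O(\log s)$ does not suffice.

\begin{proof}
Let $t:=\lceil\sqrt{d/\log_2 d}\,\rceil$, $h:=\lceil(d+1)/t\rceil$, and $N:=ht$. Divide $\{1,\dots,N\}$ into consecutive blocks $K_1,\dots,K_h$ of size $t$.

Let $\theta_1,\dots,\theta_N$ be generators of an exterior algebra that commute with the variables $z_i$. Let $\partial_i$ be the contraction with respect to $\theta_i$, and let $\partial_K$ be the product of the $\partial_i$ over $i\in K$. Define
\[
\omega:=\sum_i\theta_iz_i,\qquad P_1:=\omega^t,\qquad P_{j+1}:=\partial_{K_j}(P_j^2)\quad(1\le j<h).
\]
By induction, $P_j=\sum_SP_j[S]\,\theta_S$, where $S$ ranges over the $t$-subsets of $K_j\cup\cdots\cup K_h$ and $\theta_S$ is the ordered product. The coefficients $P_j[S]$ are homogeneous of degree $t2^{j-1}$ in the $z_i$. They satisfy
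\begin{align}\label{eq:rec}
P_{j+1}[S]=\sum\pm P_j[S_1]\,P_j[S_2],
\end{align}
where the sum is over ordered partitions $(S_1,S_2)$ of $S\cup K_j$ into two $t$-sets. Put $f:=P_h[K_h]$, so that $P_h=f\,\theta_{K_h}$.

(Nonzero). The polynomials $P_1[S]$ are standard polynomials in distinct sets of variables, so they are linearly independent. Suppose that the $P_j[S]$ are linearly independent. Since they are homogeneous of one degree, their ordered products in pairs are linearly independent too. Different sets $S$ use disjoint nonempty families of pairs in~\eqref{eq:rec}. Hence the $P_{j+1}[S]$ are linearly independent. In particular, $f\ne0$.

(Identity). Substitute $z_i=X^{i-1}Y$ with $X,Y\in M_d$. Since $N-1\ge d$, the Cayley--Hamilton theorem gives scalars $c_1,\dots,c_N$ with $c_N=1$ and $\sum_ic_iz_i=0$. The antiderivation $\partial:=\sum_ic_i\partial_i$ then annihilates $\omega$, and hence $P_1$. It anticommutes with each $\partial_i$, so by induction it annihilates every $P_j$. The coefficient of $\theta_{K_h\setminus\{N\}}$ in $\partial P_h$ is $\pm f$. Thus $f=0$ under this substitution, and \eqref{eq:alg} is a nonzero identity of $M_d$.

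(Size). The coefficients of $\omega,\omega^2,\dots,\omega^t$ can be computed with $N^{O(t)}$ gates. Each application of~\eqref{eq:rec} to all $S$ takes $O(N^t4^t)$ gates. The total is $hN^{O(t)}$, and the degree in $x,y$ is at most $Nt2^{h-1}$. Both are $2^{O(\sqrt{d\log d})}$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}
We have lowered the general bound on the matrix size for ABPs from linear to $O(n^{2/3})$. The conjecture of Bogdanov and Wee remains open.

\paragraph{The exponent.}
Theorem~\ref{thm:DM} enters only through Lemma~\ref{lem:free}. If its threshold $p$ could be replaced by $O(p^\delta)$, then windows of total width $\Omega(e^{1/\delta})$ could be used at level $e$. The same count would give the lower bound $\Omega(d^{1+1/(2\delta)})$. Since $\delta\ge1/2$ by~\cite{DM}, this route stops at a quadratic bound.

\paragraph{Reaching the nc-rank.}
Theorem~\ref{thm:blowup} gives the first increase of the rank. By the regularity lemma~\cite{IQS17,IQS18}, $\rank_dA$ is a multiple of $d$. Hence blow-ups of size $O(r^{2/3})$ attain the nc-rank whenever it equals $r+1$. For larger gaps our argument does not improve the bound of~\cite{DM}, because it expands $A$ around a scalar point.

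\end{document}
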